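\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\one{\mathbf{1}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\fq{\mathfrak{q}}
\def\fm{\mathfrak{m}}
\def\eps{\epsilon}
\def\op{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title{Quantum fluctuations on random covers of regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

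\begin{abstract}
We determine the size and the law of the error in quantum ergodicity for random covers of any fixed regular graph. On a cover with $n$ vertices, the averages of a function on the base in the eigenfunctions of the cover fluctuate at scale $n^{-1/2}$. Their distribution is Gaussian, with a variance given by the correlations of the geodesic flow. This is the Feingold--Peres conjecture for these graphs. More generally, the matrix of the function between neighbouring eigenfunctions converges to the Gaussian orthogonal ensemble.
\end{abstract}

\maketitle

\section{Introduction}
Large regular graphs are a standard testing ground for the conjectures of quantum chaos. The pseudo-differential calculus of Le~Masson (\cite{LM14}) led to the quantum ergodicity theorem of \cite{AL15}, later extended in \cite{Ana17,AS19,BLS26}. On an expander with $n$ vertices and few short cycles, it says that $\langle\psi_j,a\psi_j\rangle$ is small for most eigenfunctions $\psi_j$, if $a$ is a bounded function of mean zero. As on manifolds (\cite{Zel94}), the rate obtained is at best logarithmic. Feingold and Peres (\cite{FP86}, see also \cite{EFK95}) predicted much more. The matrix elements should be of the size of the square root of the level spacing, here $n^{-1/2}$, and they should be Gaussian, with a variance dictated by the classical dynamics.

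The purpose of this paper is to prove this prediction for random covers of a fixed regular graph. The degree, the observable and the classical dynamics are all fixed, and only the number of sheets grows.

Gaussian fluctuations are known for Wigner matrices (\cite{CES22,BL22}), which have no classical dynamics, and the variance is known for certain arithmetic families (\cite{LS04}). For uniformly random regular graphs of fixed degree, the eigenvalue statistics were recently identified (\cite{OAI26,HHW26}), and the eigenfunctions are locally Gaussian waves (\cite{BS19,HHW26}). In that model, invariance under all relabellings of the vertices gives strong bounds on matrix elements (\cite{BKY17,Rel26}). This symmetry gives nothing here, since the relabellings that preserve the law of a cover also preserve $a$. For random covers, local laws and Gaussian waves are studied in \cite{HX26,DM26}. Such local descriptions do not identify fluctuations of order $n^{-1/2}$.

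Let $X$ be a finite connected $d$-regular graph with $n_0$ vertices, where $d=q+1\geq3$. Loops and multiple edges are allowed. Let $X_N$ be its random $N$-sheeted cover, defined by an independent uniform permutation for each edge, and put $n=n_0N$. Let $(\lambda_j,\psi_j)$ be any real orthonormal eigenbasis of the adjacency matrix $A$ of $X_N$. We fix a real function $a$ of mean zero on $X$, lift it to $X_N$, and write
\[ \kappa_{ij}=\sqrt n\,\langle\psi_i,a\psi_j\rangle . \]
We denote by $\rho$ the Kesten--McKay density on $I=(-2\sqrt q,2\sqrt q)$.

The paper is organized as follows. In section \ref{s:waves} we introduce scattering on partially glued covers, and the variance
\begin{equation}\label{e:V}
 \cV_a(E)=\frac{(d^2-E^2)^2}{dq^3}\sum_{|\nu|<d}\frac{V_{\rm cl}(a_\nu)}{|1-\nu\mu^2+q\mu^4|^2},
 \qquad q\mu+\mu^{-1}=E\in I .
\end{equation}
Here $a_\nu$ is the component of $a$ in the $\nu$-eigenspace of $X$. The \emph{classical variance} is $V_{\rm cl}(f)=\sum_{r\in\Z}C_f(|r|)$, where $C_f(r)$ is the mean of $f(x_0)f(x_r)$ over the non-backtracking paths $(x_0,\ldots,x_r)$ of $X$. Thus $\cV_a(E)$ is the classical variance of $a$ after applying an explicit multiplier, which depends on the wavelength.

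In section \ref{s:conservation} we build the cover edge by edge. At a fixed real energy, $a$ defines a quadratic form on the scattering states. We show that its trace and Hilbert--Schmidt norm can be followed from the initial state, which consists of isolated vertices, until only boundedly many edges are missing. This is the main new step. It carries the classical variance down to the scale of the level spacing.

In sections \ref{s:gauss} and \ref{s:invariance} we show that, at the end of the process, this form is invariant under rotations. Section \ref{s:gauss} adapts the entropy method of \cite{BS19,DM26,HHW26}. The idea of combining the rotation invariance of Gaussian waves with invariance under rewiring comes from \cite{HHW26}.

In section \ref{s:fluct} we deduce the Feingold--Peres law on a typical cover.

\begin{thm}\label{t:FP}
As $N\to\infty$, the measure $\frac1n\sum_j\delta_{(\lambda_j,\kappa_{jj})}$ converges weakly in probability to the law of $\big(E,\sqrt{2\cV_a(E)}\,Z\big)$, where $E$ has density $\rho$ and $Z$ is an independent standard Gaussian variable.
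\end{thm}

We obtain it from a description of all the matrix elements between neighbouring eigenfunctions. Let $E$ be uniform in $I$ and independent of $X_N$, and put
\[ \zeta_j=n(\lambda_j-E),\qquad \cJ_M=\{j:|\zeta_j|\leq M\}. \]
Let $\mathsf W_r$ be an independent $r\times r$ matrix of the Gaussian orthogonal ensemble, with variance $1$ off the diagonal and $2$ on the diagonal.

\begin{thm}\label{t:GOE}
Multiply the $\psi_j$ by independent uniform signs. Fix $M>0$ and $r\geq1$, and write $\zeta=(\zeta_j)_{j\in\cJ_M}$, in increasing order, and $\kappa=(\kappa_{ij})_{i,j\in\cJ_M}$. For every bounded uniformly continuous function $f$,
\[ \E\Big[1_{\{|\cJ_M|=r\}}\Big(f(E,\zeta,\kappa)-f\big(E,\zeta,\sqrt{\cV_a(E)}\,\mathsf W_r\big)\Big)\Big]\longrightarrow0 . \]
\end{thm}

Both theorems are statements in distribution, and allow $o(n)$ exceptional eigenfunctions. Exceptions do occur in general, since the eigenfunctions of $X$ lift to $X_N$. We do not claim convergence of moments, and we treat functions on $X$ rather than the general symbols of \cite{LM14}.

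\section{Waves on partially glued covers}\label{s:waves}
We write $\|\cdot\|$ for the Euclidean or Hilbert--Schmidt norm, $\|\cdot\|_\op$ for the operator norm, and $\diag M$ for the vector of diagonal entries of $M$. Until the end of section \ref{s:gauss}, $E\in I$ is a fixed transcendental number. Constants may depend on $X$, $a$ and $E$.

\subsection{Spherical functions}
Write $E=2\sqrt q\cos\theta$ with $0<\theta<\pi$, and put
\[ \mu=q^{-1/2}e^{-i\theta},\qquad \gamma=\frac{\mu}{1-\mu^2},\qquad c_E=\frac{d^2-E^2}{qd}. \]
The Green function of the $d$-regular tree at $E+i0$ equals $-\gamma\mu^r$ at distance $r$. Its imaginary part is $\pi\rho(E)\phi_E(r)$, where $\pi\rho(E)=|\im\mu|/c_E$ and $\phi_E$ is the spherical function (see \cite{FTN91}). For $|u|<1$ define
\[ \cV_a(E,u)=C_a(0)+\sum_{r\geq1}u^r\,dq^{r-1}\phi_E(r)^2\,C_a(r). \]
This is analytic in $u$. We have $C_a(r)=\sum_\nu\phi_\nu(r)C_{a_\nu}(0)$ and
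\[ \sum_{r\geq0}\phi_\nu(r)z^r=\frac{qd-\nu z}{d(q-\nu z+z^2)},\qquad
 V_{\rm cl}(a_\nu)=\frac{(q-1)(d+\nu)}{d(d-\nu)}\,C_{a_\nu}(0). \]
Since $q^r\phi_E(r)^2$ is a linear combination of $1$ and $e^{\pm2ir\theta}$, we can sum the series by taking $z=u$ and $z=ue^{\pm2i\theta}$. This gives $\cV_a(E,u)\to\cV_a(E)$ as $u\uparrow1$. A component with $\nu=-d$ contributes zero.

\subsection{Scattering states}
Let $\cH$ be the set of half-edges of $X$, with its involution $e\mapsto\bar e$, whose matrix is $\sigma$. The cover has $N$ half-edges of each \emph{type} $e\in\cH$. Let $\iota$ be the incidence matrix between its vertices and its half-edges, and $\iota_Y$ the restriction to a set $Y$ of columns.

Suppose that some pairs of half-edges have been glued. They form a set $C$ with an involution $\Pi$, and a graph with adjacency matrix $A_C$. The remaining half-edges are \emph{open} and form a set $O$.

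A \emph{solution} consists of numbers $\psi(x)$ and $\psi(b)$, attached to vertices and half-edges, with $\sum_{b\text{ at }x}\psi(b)=E\psi(x)$. For $b\in C$ we require $\psi(b)$ to be the value at the opposite end of the edge. For $b$ at $x$ we use the non-backtracking amplitudes of \cite{Ana17},
\[ \alpha_b=\psi(b)-\mu\psi(x),\qquad \beta_b=\psi(x)-\mu\psi(b). \]
The equations become $\psi=\gamma\iota\alpha$ on vertices, $\beta=\Sigma\alpha$ with $\Sigma=\mu(\iota^T\iota-1)$, and $\Pi\alpha_C=\beta_C$.

Since $\mu$ is transcendental, $R=(\Pi-\Sigma_{CC})^{-1}$ exists. We extend it by zero. A solution is freely determined by $\alpha_O$, through $\alpha=F\alpha_O$ with $F=(1+R\Sigma)|_O$. We define the scattering states, the scattering matrix, and the two forms associated with $a$:
\[ \Psi=\gamma\iota F,\qquad S=(\Sigma+\Sigma R\Sigma)_{OO},\qquad P=\Psi^Ta\Psi,\qquad Q=\Psi^*a\Psi . \]
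Thus $\beta_O=S\alpha_O$ and $S^T=S$.

We have $\psi(b)-\bar\mu\psi(x)=c_1\alpha_b+c_2\beta_b$, where
\[ c_1=\frac{1-|\mu|^2}{1-\mu^2},\qquad c_2=\frac{\mu-\bar\mu}{1-\mu^2},\qquad |c_1|^2+|c_2|^2=1 . \]
Green's formula $\sum_{b\in O}\im\big(\overline{\psi(b)}\psi(x)\big)=0$ shows that $U=c_1+c_2S$ is unitary. The solution $\bar\psi$ has amplitudes $\overline{U\alpha_O}$. Therefore
\begin{equation}\label{e:ward}
\begin{gathered}
 \|S^{\pm1}\|_\op\lesssim1,\qquad \textstyle\sum_{c}|S_{bc}|^2=1+O(|S_{bb}|),\\
 P=UQ,\qquad UQU^*=\overline Q .
\end{gathered}
\end{equation}

Let $G_O=(A_C+\mu\iota_O\iota_O^T-E)^{-1}$. This is the Green function at $E+i0$ of the $d$-regular graph obtained by attaching a tree to each open half-edge. Solving the equations with a source gives
\begin{equation}\label{e:green}
 G_O=-\gamma(1+\mu\,\iota R\iota^T),\quad \Psi=-G_O\iota_O,\quad
 \iota_O^T\Psi=\frac{\mu+S}{1-\mu^2},\quad \Psi\Psi^*=\frac{\im G_O}{|\im\mu|}.
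\end{equation}

\subsection{Gluing}
Let us glue a set $J\subset O$ according to an involution $\sigma$. We denote the new objects by primes. We also write $J$ for the matrix with columns $\delta_b$, $b\in J$. Put
\[ T=(\sigma-S_{JJ})^{-1},\qquad \Theta=JTJ^T,\qquad V=(1+\Theta S)|_{O'} . \]
Block inversion gives $R'=R+F\Theta F^T$ and $F'=FV$. Hence
\begin{equation}\label{e:glue}
\begin{gathered}
 S'=(S+S\Theta S)_{O'O'},\qquad P'=V^TPV,\qquad Q'=V^*QV,\\
 \Psi'=\Psi V,\qquad G_{O'}=G_O-(1-\mu^2)\Psi\Theta\Psi^T .
\end{gathered}
\end{equation}

\subsection{Subtracting a coboundary}
To control $\tr Q$ we replace $P$ by a form whose diagonal is initially zero. Let $v$ be a diagonal matrix whose entries $v_e$ depend only on the type, and let $v^\sigma$ have entries $v_{\bar e}$. Put
\[ \widetilde P_0=\gamma^2\iota^Ta\iota+\Sigma v\Sigma-v^\sigma,\qquad \widetilde P=F^T\widetilde P_0F,\qquad \fm=\tr(R\widetilde P_0). \]
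Let $B$ be the non-backtracking matrix of $X$, so that $(B\sigma)_{ee'}=1$ exactly when $e\neq e'$ are at the same vertex. As $\sigma-\mu^2B\sigma$ is invertible, we can choose $v$ so that $\diag\widetilde P_0=0$.

The form we added is $\sum_b(v_b\beta_b^2-v^\sigma_b\alpha_b^2)$, and it cancels on each glued edge. So $\widetilde P=P+SvS-v^\sigma$. On $C$ we have $\Sigma R\Sigma=\Pi R\Pi-\Pi-\Sigma$, which gives $\tr R(\Sigma v\Sigma-v^\sigma)=\sum_{b\in O}v_bS_{bb}$. Using \eqref{e:green} and $\tr a=0$, we obtain
\begin{equation}\label{e:mean}
\begin{gathered}
 |\tr Q|\lesssim|\fm|+|O|^{1/2}\|\diag S\|,\\
 \fm'=\fm+\tr(\Theta\widetilde P),\qquad \widetilde P'=V^T\widetilde PV .
\end{gathered}
\end{equation}

\section{Conservation laws}\label{s:conservation}
We start with all half-edges open. At \emph{level} $k$ there are $k$ open half-edges of each type, forming a set $O_k$. To pass to level $k-1$ we choose one open half-edge $b_e$ of each type, independently and uniformly, and glue $b_e$ to $b_{\bar e}$. At level $0$ we obtain $X_N$. Given $X_N$, the set $O_k$ is a uniform sample of $k$ edges above each edge of $X$.

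\begin{prop}\label{p:cons}
Let $N\to\infty$ and then $k\to\infty$. At level $k$ we have, in probability,
\[ \frac{\|\diag S\|^2}{k}\to0,\qquad \frac{\tr Q}{\sqrt n}\to0,\qquad
 \frac{\tr Q^2}{n}\to\frac{\cV_a(E)}{c_E^2},\qquad \frac{\|Q\|_\op}{\sqrt n}\to0 . \]
In the same iterated limit, $n^{-1/2}\|\Psi\|$, $n^{-1}\|G_Oa\Psi\|$ and $n^{-3/2}\|G_OaG_O\|$ are bounded in probability.
\end{prop}

The proof occupies the rest of this section.

\subsection{The stopped process}
Put $\eps=1/100$ and $\tau=k^{(\eps-1)/2}$. Let $\E_k$ be the expectation given the state at level $k$. Let $\one$ be the $O\times\cH$ matrix whose columns are the indicators of the types, so that $\E_kJ=\one/k$.

For a monomial $f(s)=s^i\bar s^j$, applied entry by entry, put
\[ h_f=k^{-1}\one^Tf(S)\one,\qquad w_f=h_f\sigma . \]
For $f=|s|^2$ only, we put instead $w_f=h_f\sigma-\Omega$, where $\Omega$ is the projection on constants. By Schur's inequality for entrywise products, $\|f(S)\|_\op\lesssim1$.

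We fix a small $\eta>0$, then a small $\delta>0$, then a large integer $p$, and put $\Xi=\sum_{b,c}|S_{bc}|^{2p}$. We run the process down to a large level $k_0$, and stop it as soon as one of the following conditions fails:
\begin{gather}
 \|\diag S\|^2\leq k^\eps,\qquad \Xi\leq k/2, \label{e:H1}\\
 \|w_f\|\leq\eta\quad\text{if }k\leq\delta N\text{ and }f\in\{s,s^2,|s|^2,|s|^4\}, \label{e:H2}\\
 \|Q\|^2\leq Nk^\eps,\qquad \|Q\one\|^2\leq Nk^{7\eps},\qquad |\fm|\leq\sqrt N . \label{e:H3}
\end{gather}
They hold at level $N$ when $N$ is large. Up to constants, the bounds on $Q$ imply the same bounds on $P$ and $\widetilde P$.

A step is \emph{bad} if an off-diagonal entry of $S_{JJ}$ exceeds $0.9$ in modulus, or if two entries on or above the diagonal exceed a small constant $c_0$. If a step is not bad, then $S_{JJ}=S_0+O(c_0)$ with $\|S_0\|_\op\leq0.9$ or $(\sigma S_0)^2=0$. So $T$ is bounded.

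Let $D$ be the diagonal part of $S_{JJ}$. On a bad step we replace $T$ by $\sigma+\sigma D\sigma$, define the primed quantities by \eqref{e:glue} and \eqref{e:mean}, and then stop. All one-step estimates below concern states at which the process has not stopped. Expectations at level $k$ are restricted to the event that this level is reached.

Put
\[ \varepsilon_*=\sum_{e\neq e'}\big(|S_{b_eb_{e'}}|+|S_{b_eb_e}S_{b_{e'}b_{e'}}|\big),\qquad
 \varepsilon_e=\varepsilon_*+|S_{b_{\bar e}b_{\bar e}}| . \]
Since $(\sigma-S_{JJ})(\sigma+\sigma D\sigma)=1+O(\varepsilon_*)$, we always have
\begin{equation}\label{e:T}
 T=\sigma+\sigma D\sigma+O(\varepsilon_*),\qquad |T_{ee'}-\sigma_{ee'}|\lesssim\min(\varepsilon_e,\varepsilon_{e'}).
\end{equation}
By \eqref{e:ward} and \eqref{e:H1},
\begin{equation}\label{e:eps}
 \E_k\varepsilon_*^2\lesssim k^{-1},\qquad \E_k\|S_{JJ}\|^2\lesssim\tau^2,\qquad \E_k[\varepsilon_e^2\mid b_e]\lesssim\tau^2 .
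\end{equation}

Let $\cE=VV^*-1$ and $Y=T(J^TS-S_{JJ}J^T)$. Then
\[ \cE=JY+Y^*J^T+J(YY^*-1)J^T. \]
The row $e$ of $Y$ differs from the row $b_{\bar e}$ of $S$ by $O(\varepsilon_e)$, and the row $e$ of $TS_{JJ}$ is $O(\varepsilon_e)$. Let $W_e$ be the matrix with the two columns $\delta_{b_e}$ and $S^*\delta_{b_e}$. Using \eqref{e:ward} we get
\begin{equation}\label{e:E}
 \cE=J\sigma J^TS+S^*J\sigma J^T+\sum_{e,e'}W_eK_{ee'}W_{e'}^*,
\end{equation}
where $\|K_{ee'}\|\lesssim\|S_{JJ}\|$ and $\|K_{ee}\|\lesssim\varepsilon_e$.

\begin{lem}\label{l:step}
Let $M,M_1,M_2$ be matrices determined by the state at level $k$. Then
\begin{gather*}
 \E_kM_1\Theta M_2=k^{-2}M_1\one\sigma\one^TM_2+O\big(\tau k^{-1}\|M_1\|\|M_2\|\big),\\
 \big\|\E_k\cE-k^{-2}(\one\sigma\one^TS+S^*\one\sigma\one^T)\big\|_\op\lesssim\tau k^{-1}.
\end{gather*}
If $\Lambda$ is $\Theta$ or $\cE$, then
\[ \E_k\|M_1\Lambda M_2\|^2\lesssim\tau^2k^{-1}\|M_1\|^2\|M_2\|^2,\qquad
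 \E_k|\tr M\Lambda|^2\lesssim\tau^2k^{-1}\|M\|^2 . \]
\end{lem}

\begin{proof}
Since $b_e$ and $b_{\bar e}$ are independent, $\E_kJ\sigma J^T=k^{-2}\one\sigma\one^T$. We also have $\E_k\|MW_e\|^2\lesssim\|M\|^2/k$, and $\E_k\|W_{e'}^*MW_e\|^2\lesssim\|M\|^2/k^2$ if $e\neq e'$. Expand each expression over the pairs $(e,e')$, using \eqref{e:T} or \eqref{e:E}. For $e\neq e'$ we use independence, together with Cauchy--Schwarz and \eqref{e:eps} for the means. For $e=e'$ the coefficient is $O(\varepsilon_e)$, and we first condition on $b_e$.
\end{proof}

We write $r_k$ for nonnegative numbers whose sum over $k$ is bounded independently of $N$. Examples are $Ck^{-1-\eps}$ and $Ck^{-1}1_{\{k>\delta N\}}$.

\begin{lem}\label{l:iter}
Suppose that $L\geq0$ and $\E_kL'\leq(1-\varkappa/k+r_k)L+s_k$, where $0\leq\varkappa\leq2$ and the $s_k\geq0$ are deterministic. Then for every $t>0$,
\[ \E\big[k^{-\varkappa}L_k\big]+t\,\P\Big(\max_{j\geq k}j^{-\varkappa}L_j>t\Big)
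 \lesssim N^{-\varkappa}L_N+\sum_{j>k}j^{-\varkappa}s_j . \]
\end{lem}

\begin{proof}
We have $\E_k(k-1)^{-\varkappa}L'\leq(1+Cr_k+Ck^{-2})k^{-\varkappa}L+Ck^{-\varkappa}s_k$. Divide by the bounded product of these factors and add the remaining source terms. This gives a nonnegative supermartingale.
\end{proof}

Note that the hypothesis remains true when $\varkappa$ is decreased.

\subsection{Averages of the scattering matrix}
\begin{lem}\label{l:ricc}
Let $f$ be a nonconstant monomial, $h=h_f$, and $\Delta h=(k-1)h'-kh$. Then
\[ \E_k\Delta h=-2h+h\sigma h+O_f(\tau),\qquad \E_k\|\Delta h\|^2\lesssim_fk^\eps. \]
\end{lem}

\begin{proof}
We first add $S\Theta S$ to $S$, and then delete the rows and columns in $J$. The deleted rows are $(1+S_{JJ}T)J^TS$. The deletion therefore contributes $-2h+O(\tau)$ to the mean, and has bounded second moment. For $f=s$, the addition is covered by lemma \ref{l:step} with $M_1^T=M_2=S\one$.

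Suppose that $\deg f\geq2$. On sets bounded in operator norm, the map $M\mapsto\one^Tf(M)\one$ is Lipschitz for the trace norm, because its gradient is bounded in operator norm. So $\Delta h$ is bounded. At a mean cost $O(\tau)$ we can also replace $S\Theta S$ by $\Lambda=\sum_eu_eu_{\bar e}^T$, where $u_e=S\delta_{b_e}$.

Now expand $f(S+\Lambda)$. The terms linear in $\Lambda,\bar\Lambda$ have mean $O(1/k)$, since $\E_k\Lambda$ has trace norm $O(1/k)$. The terms with a factor $S$ and at least two factors $\Lambda$ have mean $O(k^{-2}\sum|S_{bc}|)=O(k^{-1/2})$. In $f(\Lambda)$, the terms in which all factors have the same index $e$ give $h\sigma h$, by independence.

Each remaining term is a product of two bounded sums, the first of which involves two different vectors $u_e$ and $u_{e'}$. In degree two, this sum is the $(b_e,b_{e'})$ entry of a matrix of bounded operator norm. In higher degree it is $O(\sum_{e\neq e'}\sum_c|u_e(c)|^2|u_{e'}(c)|)$. In both cases its mean modulus is $O(k^{-1/2})$.
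\end{proof}

It follows that $w=w_f$ satisfies
\[ w'=w+k^{-1}(-w+w^2)+\text{error}, \]
where the largest partial sum of the errors above level $k$ has mean $O(\tau)$. For $f=|s|^2$ we used that the rows and columns of $h$ have sums $1+O(\tau)$, by \eqref{e:ward}.

The initial value $w_N$ is $f(\mu)B$, or $B/q-\Omega$ when $f=|s|^2$. In the four cases of \eqref{e:H2}, it has no eigenvalue in $[1,\infty)$. Indeed, $e^{i\theta}$ is transcendental, and $B/q$ is doubly stochastic and irreducible. By Gronwall's lemma, $w$ converges in probability at level $k=tN$ to
\begin{equation}\label{e:w}
 w(t)=t\,w_N\big(1-(1-t)w_N\big)^{-1},
\end{equation}
uniformly for $t$ bounded away from $0$.

We choose $\delta$ so that $\|w(t)\|\leq\eta/4$ for $t\leq\delta$. Let $\widehat w$ be $w$ minus the accumulated errors. If these stay below $\eta/8$, then for $k\leq\delta N$
\[ \|\widehat w'\|\leq(1-1/k)\|\widehat w\|+(\eta^2+\eta/8)/k, \]
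so $\|\widehat w\|$ stays below $\eta/2$. Thus \eqref{e:H2} stops the process with probability $O(k_0^{-1/4})+o(1)$.

For $f=|s|^{2p}$, lemma \ref{l:ricc} and \eqref{e:H1} give $\E_k\Xi'\leq(1-\frac3{2k})\Xi+C_p\tau$. Initially $\Xi=|\cH|q^{1-p}N$. We apply lemma \ref{l:iter} with $\varkappa=1$ and with $\varkappa=3/2$. The condition on $\Xi$ fails with probability at most $Cq^{-p}+C_pk_0^{-1/4}$, and
\[ \E\,\Xi_k\leq Cq^{-p}k^{3/2}N^{-1/2}+C_pk\tau . \]
A step is bad with conditional probability $O(0.81^{-p}\,\Xi/k^2+\tau^4)$. So a bad step occurs with total probability at most $C(0.81q)^{-p}+C_pk_0^{-1/4}$. Note that $0.81q>1$.

\subsection{Functions of the type}
The mean of $\cE$ is not negligible in the directions of $\one$. We compensate for this with the norm
\[ \|u\|_\Gamma^2=\tr(u^*\Gamma u),\qquad \Gamma=1+\tau^2\one\one^T, \]
defined on matrices with rows indexed by $O$. We have $1\leq\Gamma\leq2k^\eps$.

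Write $V\one'=\one+z$, so that $z=-J+\Theta S\one-JTS_{JJ}$ and $\|z\|\lesssim\sqrt k$. Only the rows $b_e$ of $z$ are nonzero. By \eqref{e:T} and \eqref{e:eps}, the mean square of the row $b_e$, given $b_e$, is $O(k^\eps)$. With lemma \ref{l:step} we get
\begin{equation}\label{e:z}
 \|\E_kzz^*\|_\op\lesssim\tau^2,\qquad \E_kz=k^{-1}\one(\sigma h_s-1)+O(\tau k^{-1/2}).
\end{equation}

\begin{lem}\label{l:vec}
If $u'=V^*(u+\xi)$, then
\[ \E_k\|u'\|_{\Gamma'}^2\leq(1+r_k)\|u\|_\Gamma^2+2\re\langle u,\E_k\xi\rangle_\Gamma+Ck^{4\eps}\E_k\|\xi\|^2 . \]
\end{lem}

\begin{proof}
The matrix $\Lambda=V\Gamma'V^*-\Gamma$ equals
\[ \cE+\tau'^2(\one z^*+z\one^T+zz^*)+(\tau'^2-\tau^2)\one\one^T . \]
Hence $\|\Lambda\|_\op\lesssim k^\eps$ and $\|\E_k\Lambda^2\|_\op\lesssim k^{3\eps-1}$. Let $y$ be a unit vector and $t=\|\one^Ty\|\leq\sqrt k$. Note that $\tau'^2-\tau^2\leq\tau'^2/k$. For $k\leq\delta N$, lemma \ref{l:step}, \eqref{e:z} and \eqref{e:H2} give
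\[ \E_k\,y^*\Lambda y\leq-\frac{\tau^2t^2}{2k}+Ck^{-3/2}t+C\tau^3\lesssim k^{-1-\eps}. \]
For $k>\delta N$ the same computation gives $\E_k\Lambda\leq Ck^{-1}\Gamma$. So $\E_k\Lambda\leq r_k\Gamma$ at all levels. Now expand $\tr(u+\xi)^*(\Gamma+\Lambda)(u+\xi)$, and use
\[ \E_k\|\Lambda u\|\|\xi\|\lesssim k^{-1-\eps}\|u\|^2+k^{4\eps}\E_k\|\xi\|^2 . \qedhere \]
\end{proof}

Take $u=Q\one$ and $\xi=Qz$. By \eqref{e:z}, the quantity $L=\|Q\one\|_\Gamma^2$ satisfies
\[ \E_kL'\leq(1-1/k+r_k)L+CNk^{6\eps-1},\qquad L_N\lesssim N^{1+\eps}. \]
By lemma \ref{l:iter} with $\varkappa=7\eps$, the condition on $Q\one$ fails with probability $O(k_0^{-\eps})$.

\subsection{Diagonal entries}
\begin{lem}\label{l:diag}
Let $f=s^2$ or $f=|s|^2$. Suppose that $x'=(x+f(S)J\sigma x_J+\xi)|_{O'}$, where
\[ k\,\E_k\|\xi\|^2+k^2\|\E_k\xi\|^2\leq\nu . \]
If $f=|s|^2$, suppose also that $|\sum_bx_b|^2\leq k\nu$. Put $\langle x\rangle=\one^Tx/k$. Then
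\begin{equation}\label{e:xbar}
\begin{gathered}
 \E_k\langle x'\rangle=\langle x\rangle+\frac1{k-1}\Big(w_f\langle x\rangle+O\big(\sqrt{(\tau^2\|x\|^2+\nu)/k}\,\big)\Big),\\
 \E_k\|\langle x'\rangle-\langle x\rangle\|^2\lesssim k^{-2}(\|x\|^2/k+\nu).
\end{gathered}
\end{equation}
For a suitable constant $C_1$, the quantity $L=\|x\|^2+C_1k\|\langle x\rangle\|^2$ satisfies
\[ \E_kL'\leq\Big(1-\frac1{2k}+r_k\Big)L+\frac{C\nu}k. \]
\end{lem}

\begin{proof}
Put $y=f(S)J\sigma x_J+\xi$. Then
\[ (k-1)(\langle x'\rangle-\langle x\rangle)=\langle x\rangle-x_J+\one^Ty-y_J. \]
Here $\E_kx_J=\langle x\rangle$ and $\one^T\E_ky=h_f\sigma\langle x\rangle+O(\sqrt{\nu/k})$. Moreover $\E_k\|y_J\|\lesssim(\tau\|x\|+\sqrt\nu)/\sqrt k$, and $\one^Tf(S)J$ is bounded. In the second case we also have $\Omega\langle x\rangle=O(\sqrt{\nu/k})$. This proves \eqref{e:xbar}.

Let $k\leq\delta N$. By \eqref{e:H2} for $|s|^4$ we have $\E_k\|y\|^2\lesssim(\eta\|x\|^2+\nu)/k$. We also have $\|\E_ky\|\lesssim(\sqrt k\|\langle x\rangle\|+\sqrt\nu)/k$. Write $\|x'\|^2=\|x+y\|^2-\|x_J+y_J\|^2$ and use $\E_k\|x_J\|^2=\|x\|^2/k$. If $\eta$ is small enough, this and \eqref{e:xbar} give
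\begin{align*}
 \E_k\|x'\|^2&\leq\Big(1-\frac3{4k}\Big)\|x\|^2+\frac Ck\big(k\|\langle x\rangle\|^2+\nu\big),\\
 (k-1)\E_k\|\langle x'\rangle\|^2&\leq\Big(1-\frac3{4k}\Big)k\|\langle x\rangle\|^2+\frac Ck\big(\tau^2\|x\|^2+\nu\big).
\end{align*}
We take $C_1=4C$. For $k>\delta N$ the same estimates hold with an additional term $O(L/k)$, which is absorbed in $r_kL$.
\end{proof}

We will use the following observation. Let $g\geq0$ be a scalar random variable, and suppose that $|\xi_c|\leq g\sum_e|S_{cb_e}|^2$. Since $(|S_{bc}|^2)$ is bounded in operator norm, Cauchy--Schwarz shows that $\xi$ satisfies the hypothesis of the lemma with $\nu\lesssim k\,\E_kg^2$.

For $x=\diag S$ and $f=s^2$, formulas \eqref{e:glue} and \eqref{e:T} give
\[ \xi_c=\sum_eS_{cb_e}S_{cb_{\bar e}}+O\Big(\varepsilon_*\sum_e|S_{cb_e}|^2\Big). \]
The first sum has mean square norm $O(1/k)$, and its mean has norm $O(1/k)$. So $\nu=O(1)$. Initially $x=0$. By lemma \ref{l:iter} with $\varkappa=\eps$, the condition on $\diag S$ fails with probability $O(k_0^{-\eps})$.

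For $x=\diag M$, where $M=P$ or $M=\widetilde P$, we find
\[ \xi_c=2\sum_eM_{cb_e}S_{b_{\bar e}c}
 +O\Big(\sum_{e,e'}\varepsilon_e|M_{cb_e}||S_{b_{e'}c}|\Big)+O\Big(g\sum_e|S_{cb_e}|^2\Big), \]
with $g=\sum_{e\neq e'}|M_{b_eb_{e'}}|+\sum_e\varepsilon_e|M_{b_eb_e}|$. By independence, the first term contributes $O((\|M\|^2+\|M\one\|^2)/k)$ to $\nu$. By \eqref{e:eps} and Cauchy--Schwarz, the other two contribute $O(\tau^2\|M\|^2)$. So we can take $\nu=CNk^{7\eps-1}$.

The same holds for $M=Q$, with $f=|s|^2$ and the real part of the first term. The additional hypothesis on $\tr Q$ follows from \eqref{e:mean}. Since $\diag\widetilde P$ is initially zero, lemma \ref{l:iter} with $\varkappa=1/2$ gives
\begin{equation}\label{e:diag}
\begin{gathered}
 \E\|\diag\widetilde P\|^2\lesssim Nk^{7\eps-1},\\
 \E\big(\|\diag P\|^2+\|\diag Q\|^2\big)\lesssim\sqrt{Nk}+Nk^{7\eps-1}.
\end{gathered}
\end{equation}

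\subsection{Traces}
By lemma \ref{l:step}, the increment $\tr(\Theta\widetilde P)$ of $\fm$ has mean square $O(Nk^{2\eps-2})$. Its conditional mean is bounded by a constant times
\[ k^{-3/2}\|\widetilde P\one\|+\tau\big(k^{-1}\|\widetilde P\|+k^{-1/2}\|\diag\widetilde P\|\big), \]
whose expectation is $O(\sqrt Nk^{4\eps-3/2})$. Doob's inequality gives
\begin{equation}\label{e:m}
 \E\max_{k\geq k_0}|\fm|\lesssim\sqrt N\,k_0^{-1/4}.
\end{equation}

Let $W=(W_e)_{e\in\cH}$ and $\omega_j=\|W^*Q^jW\|$. By \eqref{e:ward}, the block $W_e^*QW_e$ is a fixed real-linear function of $Q_{b_eb_e}$ and $P_{b_eb_e}$. So \eqref{e:diag} gives
\begin{equation}\label{e:omega}
 \E\,\omega_1^2\lesssim\sqrt{N/k}+Nk^{7\eps-2}.
\end{equation}
We have
\[ \tr Q'^2=\tr Q^2+2\tr(Q^2\cE)+\tr\big((Q\cE)^2\big). \]
By lemma \ref{l:step}, the middle term has conditional mean $O(Nk^{4\eps-3/2})$ and mean square $O(N^2k^{3\eps-2})$. The last term is $O(\omega_1^2)$. Hence for $0<t\leq1$,
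\begin{equation}\label{e:Q2}
 \E\max_{k_0\leq k\leq tN}\big|\tr Q_k^2-\tr Q_{\lfloor tN\rfloor}^2\big|\lesssim N\big(\sqrt t+k_0^{-1/4}\big).
\end{equation}
By \eqref{e:m}, and by \eqref{e:Q2} with $t=1$, the two remaining conditions in \eqref{e:H3} fail with probability $O(k_0^{-\eps})$.

We have now bounded every reason for stopping. The process reaches level $k_0$ without stopping with a probability that tends to $1$ when $N$, $k_0$ and $p$ tend to infinity, in this order. The first two limits of proposition \ref{p:cons} follow from \eqref{e:H1}, \eqref{e:mean} and \eqref{e:m}.

For the operator norm we use $\tr Q^4$. Expanding $\tr((Q+Q\cE)^4)$ gives
\[ \tr Q'^4=\tr Q^4+4\tr(Q^4\cE)+2\|Q\cE Q\|^2+O\big(\omega_3\omega_1+\omega_2\omega_1^2+\omega_1^4\big). \]
Since $\omega_j\lesssim(\tr W^*Q^4W)^{j/4}$ for $j\leq4$, we have $\E_k\tr Q'^4\leq(1+C/k)\tr Q^4$. So $\E\tr Q^4=O_t(N)$ at level $\lfloor tN\rfloor$.

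Below this level, let us also stop when $\tr Q^2>KN$. By \eqref{e:Q2} this has probability $O(1/K)$. By lemma \ref{l:step}, the two explicit increments then have mean $O_K(N^2k^{-5/4})$. For the others we use $\E_k\omega_3^2\lesssim_KN^3/k$ and $\omega_2+\omega_1^2\lesssim_KN$, together with \eqref{e:omega}. Summing over $k$, we find at level $k_0$
\[ \E\tr Q^4\leq C_tN+C_KN^2\big(t^{1/4}+k_0^{-1/4}\big). \]
As $t$ and $K$ are arbitrary, this proves the fourth limit.

\subsection{The value of the variance}
Fix $t>0$ and consider the levels $k\geq tN$. Let $x=\diag P$ or $x=\diag Q$. By \eqref{e:xbar}, \eqref{e:diag}, \eqref{e:w} and Gronwall's lemma, $\langle x\rangle$ is uniformly close in probability to
\[ \big(1-(1-k/N)w_N\big)^{-1}\langle x\rangle_N . \]

Now insert \eqref{e:E} in $\tr((Q\cE)^2)$. The off-diagonal blocks of $W^*QW$ have mean square $o(1)$, and $\E\,\omega_1^2=O_t(1)$. We can therefore discard these blocks. By independence and \eqref{e:eps}, the remaining terms that contain some $K_{ee'}$ have conditional mean $O(\tau\,\E_k\omega_1^2)$. What is left is bilinear in the independent blocks $W_e^*QW_e$ and $W_{\bar e}^*QW_{\bar e}$. Its conditional mean is a fixed real quadratic form in $\langle\diag P\rangle$ and $\langle\diag Q\rangle$.

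By independence, the conditional second moment of this bilinear term is $O((\|\diag P\|^2+\|\diag Q\|^2)^2/k^2)$. By lemma \ref{l:iter} this is bounded in probability, uniformly for $k\geq tN$. The associated martingale is therefore $o(N)$ in probability.

It follows that $n^{-1}\tr Q^2$ at level $\lfloor tN\rfloor$ converges in probability to a number $\varphi(t)$, and that $\varphi$ is real-analytic on $[0,1]$. By \eqref{e:Q2}, the third limit in proposition \ref{p:cons} exists and equals $\varphi(0)$.

We compute $\varphi(t)$ when $u=1-t<1/q$. The partially glued graph then converges locally to percolation with parameter $u$ on the universal cover of $X$, whose clusters are finite. The matrix $Q$ is block diagonal over the components. The components that are large or contain a cycle carry an arbitrarily small fraction of the half-edges. Since $\tr Q^4=O(N)$ in probability, their contribution to $n^{-1}\tr Q^2$ is negligible, by Cauchy--Schwarz.

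On a tree component, $G_O$ is the Green function of the regular tree. By \eqref{e:green}, $\Psi\Psi^*$ has the kernel $\phi_E(r)/c_E$ there. Two vertices at distance $r$ lie in the same cluster with probability $u^r$. As $\tr Q^2=\tr((a\Psi\Psi^*)^2)$, we obtain
\[ \varphi(t)=c_E^{-2}\,\cV_a(E,1-t). \]
By analytic continuation this holds for $0<t\leq1$. Hence $\varphi(0)=\cV_a(E)/c_E^2$.

\subsection{Bounds on the states}
We apply lemmas \ref{l:vec} and \ref{l:iter} to $u=\Psi^*$, with $\xi=0$. They show that $\max_k\|\Psi^*\|_\Gamma^2=O(N)$ in probability. We stop when this norm exceeds $K\sqrt N$, and let the constants depend on $K$. Then $\|\Psi\one\|\lesssim\sqrt N/\tau$.

Put $\Psi_1=G_Oa\Psi$. By \eqref{e:glue}, $\Psi_1'=(\Psi_1-(1-\mu^2)\Psi\Theta P)V$. Lemma \ref{l:step} gives
\[ \E_k\|\Psi\Theta P\|^2\lesssim N^2k^{2\eps-2},\qquad \|\E_k\Psi\Theta P\|\lesssim Nk^{4\eps-3/2}. \]
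By lemma \ref{l:vec}, $L=\|\Psi_1^*\|_\Gamma^2$ satisfies $\E_kL'\leq(1+r_k)L+CN^2k^{-5/4}$. So $\max_kL=O(N^2)$ in probability, and we stop again when $L$ exceeds a large multiple of $N^2$.

Finally, the increment of $G_OaG_O$ is a linear combination of $\Psi_1\Theta\Psi^T$, its transpose, and $\Psi\Theta P\Theta\Psi^T$. The first has mean square $O(N^3k^{\eps-2})$, and its conditional mean has norm
\[ O\big(N^{3/2}(k^{-2}\tau^{-2}+\tau k^{-1})\big)=O(N^{3/2}k^{-1-\eps}). \]
The last has mean norm $O(\E_k\|\Psi\Theta P\|\|\Psi J\|)=O(N^{3/2}k^{\eps-3/2})$. These bounds are summable in $k$, which ends the proof of proposition \ref{p:cons}. \qed

\section{Gaussian waves}\label{s:gauss}
Let $\Phi$ be the $2\times2$ matrix with diagonal entries $1$ and off-diagonal entries $E/d$.

\begin{prop}\label{p:gauss}
Fix $r$, $K$ and $\varepsilon>0$. With probability tending to $1$, the following holds for every $f:X_N\to\R^r$ with $\|f\|^2\leq Kn$ and $\|(A-E)f\|^2\leq\sqrt n$. There is a covariance matrix $\mathsf C$ such that, above each edge of $X$, the empirical law of the values of $f$ at the two ends is within L\'evy--Prokhorov distance $\varepsilon$ of the centred Gaussian law with covariance $\Phi\otimes\mathsf C$.
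\end{prop}

\begin{rem}
The proof adapts that of \cite{BS19}, with the noise used in \cite{DM26,HHW26}. We include it because we need vector values and cannot assume, as in \cite{DM26}, that the covariance of $f$ is known.
\end{rem}

\begin{proof}
Record the empirical law of $f$ on the stars above each vertex $v$ of $X$. Suppose that the statement fails. By compactness, there is a family of laws $\nu=(\nu_v)$, whose edge marginals are not of the stated form, such that each neighbourhood of $\nu$ is attained by some $f$ with probability not tending to $0$. The $\nu_v$ have finite variance and agree on edges. They are supported on the solutions of the eigenvalue equation at the centre.

For a consistent family $\pi$, put $\cB(\pi)=\sum_v\mathsf H(\pi_v)-\sum_e\mathsf H(\pi_e)$. The second sum is over the edges of $X$, and $\mathsf H$ is the discrete or differential entropy.

\smallskip\noindent\emph{An entropy inequality.}
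For a finite alphabet, the expected number of labellings of $X_N$ with star laws $\pi$ is at most $\exp(N\cB(\pi)+O(\log N))$. Indeed, there are at most $\prod_ve^{N\mathsf H(\pi_v)}$ ways to assign star patterns to the vertices. The permutation above $e$ is compatible with them with probability $e^{-N\mathsf H(\pi_e)+O(\log N)}$.

For $t,\eta>0$, let $g$ consist of $r$ independent Gaussian vectors with covariance $tc_\eta(A)$, where
\[ c_\eta(\lambda)=\frac{\eta}{\pi\rho(E)((\lambda-E)^2+\eta^2)} . \]
Let $\cN_{\eta,t}$ be the star law of the same field on the tree. By local convergence and the Gaussian Poincar\'e inequality, the star laws of $f+g$ are close to $\nu*\cN_{\eta,t}$ with probability tending to $1$.

Round $f+g$ to a grid of mesh $\varepsilon'$. The result has entropy at least $\mathsf H(g)+nr\log(1/\varepsilon')$. Next merge all values outside a ball of radius $L$ into one symbol. If $p_x$ is the probability of this symbol at $x$, the loss at $x$ is $O(p_x\log(C/(\varepsilon'p_x)))$, since $g(x)$ has bounded variance. The average of $p_x$ is $O(L^{-2})$, so the total loss is $n\,o_L(1)$.

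On the other hand, the first moment bound and Markov's inequality show that the entropy of this finite labelling is at most $N(\cB(\pi)+o(1))$. Here $\pi$ is the corresponding discretization of $\nu*\cN_{\eta,t}$, and $o(1)$ tends to zero when $N\to\infty$ and the neighbourhood of $\nu$ shrinks. Letting $L\to\infty$ and then $\varepsilon'\to0$, we obtain
\begin{equation}\label{e:ent}
 \cB(\nu*\cN_{\eta,t})\geq\frac{n_0r}2\int\log(2\pi e\,tc_\eta)\,\rho=\cB(\cN_{\eta,t}).
\end{equation}

To see the equality, interpolate linearly between the inverse covariance on the tree and the identity. These operators have range two, so the two sides of an edge are independent given its ends. The density on a finite connected union of stars is thus the product of the star densities divided by the densities of the inner edges. If $c$ is the covariance, it follows that $c^{-1}=\sum_{\rm stars}c_{\rm star}^{-1}-\sum_{\rm edges}c_{\rm edge}^{-1}$. Both sides of the equality therefore have derivative $\frac{n_0r}2(c^{-1}\dot c)(o,o)$ along the interpolation, where $o$ is any vertex. They agree at the identity.

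Now let $\eta\to0$. The residual $(A-E)g$ at the centre of a star has variance of order $\eta$. Its covariance with the values on the star is $O(\eta\log(1/\eta))$. Conditioning on it therefore has a vanishing effect on the covariance of the other coordinates, and its entropy cancels between the two sides of \eqref{e:ent}. We get
\[ \cB(\nu*\cN_t)\geq\cB(\cN_t). \]
Here $\cN_t$ is the Gaussian wave with covariance $t\phi_E$, and the star entropies are computed in the space of solutions, of dimension $dr$. The functional $\cB$ is now invariant under scaling. So $\cB(\cN_t)$ is constant, and $\cB(\nu*\cN_t)$ tends to this constant as $t\to\infty$.

\smallskip\noindent\emph{The case of equality.}
Give the space of scalar solutions on a star the Euclidean structure for which $\cN_1$ is standard. The value at the centre is represented by a unit vector $p_0$. The value at the neighbour $b$ is represented by $p_0\cos\chi+p_b\sin\chi$, where $\cos\chi=E/d$ and the unit vectors $p_b$ form a regular simplex in $p_0^\perp$. On the plane spanned by $p_0$ and $p_b$, put
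\[ M_b=\frac1d\,p_0p_0^T+\frac qd\,p_bp_b^T+\frac{q-1}{2d}\cot\chi\,(p_0p_b^T+p_bp_0^T). \]
Then $\sum_bM_b=1$. The two matrices attached to the two ends of an edge also add up to the identity of its plane. Finally, $M_b$ is positive definite on this plane, because $E^2<4q$. We tensor these objects with $\R^r$, and denote by $\pi_b$ the projection on the plane.

Let $s_v$ and $s_b$ be the gradients of the logarithms of the star and edge densities of $\nu*\cN_t$. Then $s_b$ is the conditional expectation of $\pi_bs_v$ given the values on the edge. De Bruijn's identity gives
\[ 2\frac{d}{dt}\cB(\nu*\cN_t)=\sum_v\sum_{b\text{ at }v}\E\big\langle M_b(\pi_bs_v-s_b),\pi_bs_v-s_b\big\rangle\geq0 . \]
A nondecreasing function that is bounded below by its limit is constant. Hence $\pi_bs_v=s_b$.

The Hessian of the logarithm of the star density thus commutes with every $\pi_b$. It preserves $p_0\otimes\R^r$ and each $p_b\otimes\R^r$. As the $p_b$ are not orthogonal to one another, it has the form $p_0p_0^T\otimes\mathsf a+1_{p_0^\perp}\otimes\mathsf b$. Since $\dim p_0^\perp\geq2$ and the mixed derivatives vanish, $\mathsf b$ is constant.

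Seen from the other end of an edge, the Hessian on that edge also preserves $(p_0\cos\chi+p_b\sin\chi)\otimes\R^r$. As $E\neq0$, this forces $\mathsf a=\mathsf b$, with the same value at both ends. So the $\nu_v*\cN_t$, and hence the $\nu_v$, are Gaussian with a common covariance of the form $\phi_E\otimes\mathsf C$. Their means solve the eigenvalue equation on $X$, and vanish because $E$ is transcendental. This contradicts the choice of $\nu$.
\end{proof}

\section{Invariance under rotations}\label{s:invariance}
From now on $E$ is uniform in $I$, and $G=(A-E)^{-1}$. Propositions \ref{p:cons} and \ref{p:gauss} remain valid, by dominated convergence. We write $O_\P$ and $o_\P$ for bounds in probability, and put $u_j=\sqrt n\,\psi_j$. Then $G=\sum_ju_ju_j^T/\zeta_j$.

\subsection{Estimates on the closed graph}
Integration over $E$ gives
\begin{equation}\label{e:avg}
 \E\sum_j1_{\{\zeta_j\in[s,t]\}}\lesssim t-s,\qquad \E\sum_{j\notin\cJ_M}\zeta_j^{-2}\lesssim M^{-1}.
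\end{equation}
In particular $\|G\|=O_\P(n)$. By Boole's inequality for Stieltjes transforms, each entry of $G$ exceeds $t$ in modulus on a set of energies of measure $O(1/t)$.

At a fixed level $k$, the resolvent identity gives $G=G_O-\Psi\cT_0\Psi^T$, where
\[ \cT_0=(\Pi-\mu)-(\Pi-\mu)\iota_O^TG\iota_O(\Pi-\mu)=O_\P(1) \]
and $\Pi$ is now the final gluing of $O$. With proposition \ref{p:cons} and \eqref{e:green}, we deduce that
\begin{equation}\label{e:GaG}
 \|GaG\|=O_\P(n^{3/2}),\qquad \iota_{O_k}^TGaG\,\iota_{O_k}=O_\P(\sqrt n)\quad\text{for each fixed }k .
\end{equation}

Fix $\ell$, and put $Z=O_k$ and $Y=O_{k+\ell}\setminus O_k$. At level $k+\ell$, the set $Y$ is a uniform sample of the open half-edges. So $S_{YY}\to0$ and $n^{-1/2}P_{YY}\to0$ in probability, when $N\to\infty$ and then $k\to\infty$. Gluing $Y$, and using \eqref{e:green} and \eqref{e:glue}, we get in the same limit
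\begin{equation}\label{e:ports}
 \iota_Y^TG_Z\iota_Y\to g_0:=-\gamma(1+\mu\Pi),\qquad n^{-1/2}\iota_Y^TG_ZaG_Z\iota_Y\to0 .
\end{equation}

\begin{lem}\label{l:UI}
Fix $M$ and let $x$ be a uniform vertex. The variables $\upsilon=\sum_{j\in\cJ_M}u_j(x)^2$ are uniformly integrable as $N\to\infty$. So are the variables $|\cJ_M|$.
\end{lem}

\begin{proof}
Consider the spectral measure at $x$ of the graph with trees attached at $Z$. By \eqref{e:ports}, its density tends to $\rho$ in probability. Both are probability measures, so the convergence holds in mean total variation.

At the spectral parameter $E+iM'/n$, the Green functions of this graph and of $X_N$ differ on $X_N$ by a matrix of rank $O(k)$ and operator norm at most $2n/M'$. The mean modulus of its diagonal entries is $O(k/M')$. Let $\Lambda_{M'}(E)=\im(A-E-iM'/n)^{-1}(x,x)$. We obtain
\[ \lim_{M'\to\infty}\limsup_{N\to\infty}\ \E\int_{-d-1}^{d+1}|\Lambda_{M'}-\pi\rho|=0 . \]

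Call $j$ heavy if the sum of the $u_i(x)^2$ over $n|\lambda_i-\lambda_j|\leq2M$ exceeds $K$. Then
\[ \int_I\upsilon1_{\{\upsilon>K\}}\,dE\leq\frac{2M}n\sum_{j\text{ heavy}}u_j(x)^2 . \]
Let $M'\geq M$. If $j$ is heavy, then $\Lambda_{M'}\geq K/(10M')$ within distance $M'/n$ of $\lambda_j$. The term $j$ of $\Lambda_{M'}$ has integral at least $u_j(x)^2/n$ on this interval. If $K\geq20\pi M'\max\rho$, the right-hand side is therefore at most $4M\int|\Lambda_{M'}-\pi\rho|$. This proves the first claim. The second follows by averaging over $x$.
\end{proof}

\subsection{The space of real solutions}
Let $Y$ be a uniform sample of $\ell\geq2$ edges above each edge of $X$. We label its $m=\ell|\cH|$ half-edges by $\cH\times\{1,\ldots,\ell\}$, so that $\Pi$ is a fixed matrix. Extend the notation $\Phi$ to $1+\frac Ed\Pi$, and put
\[ \mathbf g=\Phi^{-1/2}(\iota_Y^TG\iota_Y-\re g_0)\Phi^{-1/2},\qquad
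 \mathbf h=n^{-1/2}\Phi^{-1/2}\iota_Y^TGaG\iota_Y\Phi^{-1/2}. \]
We have $\im g_0=\pi\rho(E)\Phi$ and $(1-\mu\Pi)g_0=-\mu$. The matrix
\[ U_0=c_E^{-1/2}(1-\mu\Pi)\Phi^{1/2} \]
is unitary.

The real solutions on the graph with $Y$ open are given by $\psi=G\iota_Y\Phi^{-1/2}y$, with $y\in\R^m$. For $b\in Y$, the number $\psi(b)$ is the value at the opposite end minus $(\Phi^{-1/2}y)_b$. Hence
\begin{equation}\label{e:L}
 \beta_Y=\sqrt{c_E}\,U_0(\mathbf g-i\pi\rho(E))y,\qquad n^{-1/2}\langle\psi,a\psi\rangle=y^T\mathbf hy .
\end{equation}
The vectors $\beta_Y$ form a Lagrangian subspace $\cL$ of $\C^m$, that is, a unitary image of $\R^m$. The second formula defines a quadratic form $\fq$ on $\cL$.

The pair $(\cL,\fq)$ depends only on the open graph. Its law is therefore invariant under permutations of the labels within each type. By \eqref{e:GaG} and Boole's inequality, $(\mathbf g,\mathbf h)$ is tight as $N\to\infty$.

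\begin{prop}\label{p:inv}
In any limit of the law of $(E,\mathbf g,\mathbf h)$, and conditionally on $E$, the pair $(\mathbf g,\mathbf h)$ is invariant under conjugation by $O(m)$. The pair $(\cL,\fq)$ is invariant under $SU(m)$.
\end{prop}

\begin{proof}
Take $Y$ and $Z$ as in \eqref{e:ports}. The resolvent identity gives $G_Z=G+G\iota_Z\cT\iota_Z^TG$, where
\[ \cT=(\Pi-\mu)+(\Pi-\mu)\iota_Z^TG_Z\iota_Z(\Pi-\mu) \]
is bounded and does not depend on $Y$. Put
\[ f_1=G\iota_Z,\qquad f_2=n^{-1/2}GaG\iota_Z,\qquad F_i=\Phi^{-1/2}\iota_Y^Tf_i . \]
By \eqref{e:ports}, when $N\to\infty$ and then $k\to\infty$,
\begin{align*}
 \mathbf g&=-\re\big(F_1\cT F_1^T\big)+o_\P(1),\\
 \mathbf h&=-\re\big(F_1\cT F_2^T+F_2\cT F_1^T+F_1\cT(\iota_Z^Tf_2)\cT F_1^T\big)+o_\P(1).
\end{align*}
For fixed $k$, the bounds on $\|G\|$ and $\|GaG\|$ give $\|f_i\|^2=O_\P(n)$. Moreover $(A-E)f_1=\iota_Z$ and $(A-E)f_2=n^{-1/2}af_1$ have norm $O_\P(1)$. So proposition \ref{p:gauss} applies to $(f_1,f_2)$.

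Given $(E,X_N,Z)$, the $m$ rows of $(F_1,F_2)$ are thus asymptotically independent centred Gaussian vectors with the same covariance. This law is invariant under left multiplication by $O(m)$. Letting $k\to\infty$ proves the first claim.

By \eqref{e:L}, the closed subgroup of $U(m)$ that preserves the law of $(\cL,\fq)$ contains $U_0O(m)U_0^*$. It also contains the permutations within types, and hence the group defined in the same way from another gluing.

These two copies of $O(m)$ have different Lie algebras. Indeed, by Schur's lemma the Lie algebra determines, up to a scalar, the matrix $U_0U_0^T=(1-\mu\Pi)(1-\bar\mu\Pi)^{-1}$. The off-diagonal part of this matrix is a nonzero multiple of $\Pi$. Now $\mathfrak{so}(m)$ is a maximal subalgebra of $\mathfrak{su}(m)$, since it acts irreducibly on symmetric matrices of trace zero. So the group contains $SU(m)$.
\end{proof}

\section{Fluctuations of the matrix elements}\label{s:fluct}

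\begin{proof}[Proof of theorem \ref{t:GOE}]
It is enough to work along a subsequence on which $(E,\mathbf g,\mathbf h)$ converges in law for every $\ell$. All limits below are taken as $N\to\infty$ and then $\ell\to\infty$.

\smallskip\noindent\emph{The spectrum of the form.}
By proposition \ref{p:inv}, given $E$ and $\cL$, the form $\fq$ is invariant under $SO(\cL)$. We view it as a symmetric operator for the norm $\|\beta_Y\|$.

On real solutions, $\alpha_b$ is a fixed real-linear function of $\beta_b$. So $\|\alpha_Y\|^2=\langle\beta_Y,\mathsf B^{-1}\beta_Y\rangle$, for an operator $\mathsf B$ determined by $E$ and $\cL$. By \eqref{e:ward} and proposition \ref{p:cons} at level $\ell$, the operators $\mathsf B^{\pm1}$ are bounded and $\tr\mathsf B/m=\|S\|^2/m\to1$. The matrix $Q/\sqrt n$ has the same eigenvalues as $\mathsf B^{1/2}\fq\,\mathsf B^{1/2}$. Hence $\|\fq\|=O_\P(1)$ and $\|\fq\|_\op\to0$.

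Condition on $E$, $\cL$ and the spectrum of $\fq$. Then $\tr(\fq\mathsf B)$ and $\tr((\fq\mathsf B)^2)$ are $O_\P(1)$-Lipschitz functions of a uniform rotation, and they concentrate around their means (\cite[Section 4.4]{AGZ10}). The first mean is $\tr\fq\cdot\tr\mathsf B/m$, so proposition \ref{p:cons} gives $\tr\fq\to0$. The traceless part of $\fq$ has a covariance proportional to the identity. The second mean is therefore $\tr\fq^2\,(\tr\mathsf B/m)^2+o_\P(1)$. We conclude that, in probability,
\begin{equation}\label{e:q}
 \tr\fq\to0,\qquad \tr\fq^2\to\cV_a(E)/c_E^2,\qquad \|\fq\|_\op\to0 .
\end{equation}

Let $\beta_1,\ldots,\beta_r$ be an orthonormal family in $\cL$ that is determined by $E$ and $\cL$, up to independent signs. In an eigenbasis of $\fq$ it is a uniform frame. We can write it as $m^{-1/2}(z_1,\ldots,z_r)(1+o_\P(1))$, where the $z_i$ are independent standard Gaussian vectors and the last factor is an $r\times r$ matrix. By \eqref{e:q} and Lindeberg's theorem, conditionally on $E$ and $\cL$,
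\begin{equation}\label{e:corner}
 \big(c_E\,m\,\fq(\beta_i,\beta_j)\big)_{i,j}\quad\text{converges in law to}\quad\sqrt{\cV_a(E)}\,\mathsf W_r .
\end{equation}

\smallskip\noindent\emph{The eigenfunctions.}
It remains to identify $\kappa$ with such a matrix. Put $\hat u_j=m^{-1/2}\Phi^{-1/2}\iota_Y^Tu_j$. By lemma \ref{l:UI} and the law of large numbers, for $i,j$ in any fixed window $\cJ_{M'}$,
\[ \langle\hat u_i,\hat u_j\rangle=\frac{d^2-E\lambda_j}{d^2-E^2}\,\delta_{ij}+o_\P(1)=\delta_{ij}+o_\P(1),
 \qquad \max_b|\hat u_j(b)|=o_\P(1). \]

Outside their $2\times2$ diagonal blocks, $\mathbf g$ and $\mathbf h$ have norm $O_\P(m)$, by the bounds on $\|G\|$ and $\|GaG\|$. By invariance under $O(m)$, the diagonal blocks carry only a fraction $O_\P(1/m)$ of the squared norm of the traceless part. The scalar part is $O_\P(1)$, because the law of a single diagonal entry does not depend on $\ell$. So the diagonal blocks have operator norm $o_\P(m)$, and $\|\mathbf h\|_\op=O_\P(m)$. With \eqref{e:avg} we obtain
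\begin{equation}\label{e:g}
 \Big\|\frac{\mathbf g}m-\sum_{j\in\cJ_{M'}}\frac{\hat u_j\hat u_j^T}{\zeta_j}\Big\|_\op=O_\P(M'^{-1/2})+o_\P(1).
\end{equation}

Up to the diagonal blocks, $m^{-1}\hat u_i^T\mathbf h\,\hat u_j$ is an average over pairs of sampled edges. By \eqref{e:GaG}, the entries of $n^{-1/2}GaG$ have mean square $O_\P(1)$. By lemma \ref{l:UI} and Cauchy--Schwarz, we can truncate $u_i$ and $u_j$ at a large constant with a small error. The truncated average has conditional variance $O_\P(1/\ell)$. We can therefore replace the sample by all pairs of edges, which gives
\begin{equation}\label{e:h}
 \frac{\hat u_i^T\mathbf h\,\hat u_j}m=n^{-5/2}\langle u_i,GaGu_j\rangle+o_\P(1)=\frac{\kappa_{ij}}{\zeta_i\zeta_j}+o_\P(1).
\end{equation}

We also need the eigenvalues to be separated. A Lagrangian subspace whose law is invariant under $SU(m)$ can be coupled with a uniform one so that they differ by a phase $e^{i\vartheta}$, with $|\vartheta|\leq2\pi/m$. By \eqref{e:L}, the matrix $(\mathbf g-i\pi\rho(E))(\mathbf g+i\pi\rho(E))^{-1}$ is then $e^{2i\vartheta}$ times a matrix of the circular orthogonal ensemble. At scale $1/m$, the eigenangles of this ensemble converge to a simple point process (\cite[Chapter 11]{Meh04}). So the eigenvalues of $\mathbf g/m$ of modulus at least $1/(2M)$ are separated from each other, in probability and uniformly in $m$. By \eqref{e:avg}, the $\zeta_j$ also stay away from $0$ and $\pm M$ in probability.

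Now let $M'\to\infty$ in \eqref{e:g}. With probability tending to $1$, the eigenvalues of $\mathbf g/m$ of modulus at least $1/M$ are in bijection with $\cJ_M$. They equal $1/\zeta_j+o_\P(1)$, and their unit eigenvectors are $y_j=\pm\hat u_j+o_\P(1)$.

Let $\beta_j$ be the unit vector of $\cL$ that corresponds to $y_j$ in \eqref{e:L}. These vectors are orthonormal. Like the eigenvalues, they are determined by $E$ and $\cL$, up to sign. For suitable signs, \eqref{e:L} and \eqref{e:h} give
\[ c_E\,m\,\fq(\beta_i,\beta_j)=\frac{\zeta_i\zeta_j}m\,y_i^T\mathbf h\,y_j+o_\P(1)=\kappa_{ij}+o_\P(1). \]
The choice of signs does not matter, since those of the $\psi_j$ are random. The theorem follows from \eqref{e:corner}.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:FP}]
Let $f$ be a bounded Lipschitz function on $\R^2$ whose support in the first variable is a compact subset of $I$. Put
\[ f_0(\lambda,x)=f(\lambda,x)-\E f\big(\lambda,\sqrt{2\cV_a(\lambda)}\,Z\big). \]
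This function is bounded and uniformly continuous. By the Kesten--McKay law, it is enough to show that $\frac1n\sum_jf_0(\lambda_j,\kappa_{jj})$ tends to $0$ in mean. For fixed $M$ and large $N$,
\[ \frac1n\sum_jf_0(\lambda_j,\kappa_{jj})=\frac1{2M}\int_I\ \sum_{j\in\cJ_M}f_0(\lambda_j,\kappa_{jj})\,dE . \]
We take absolute values inside the integral. By theorem \ref{t:GOE} and the uniform integrability of $|\cJ_M|$, we can replace the terms of the inner sum by bounded variables that are independent and centred, given $E$ and $|\cJ_M|$. With \eqref{e:avg} this gives
\[ \limsup_{N\to\infty}\E\Big|\frac1n\sum_jf_0(\lambda_j,\kappa_{jj})\Big|
 \lesssim\frac1M\limsup_{N\to\infty}\E|\cJ_M|^{1/2}\lesssim M^{-1/2}. \]
We conclude by letting $M\to\infty$.
\end{proof}

\end{document}
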